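\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{defn*}{Definition}

\newcommand{\Prb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\PP}{\mathcal{P}}

\begin{document}

\title{Rigorous Confidence Intervals of Any Width on Critical Thresholds in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ball used simulations of finite blocks to obtain $99.9999\%$ confidence intervals, of widths $0.0005$ and $0.0008$, for the bond and site percolation thresholds of the simple cubic lattice. We prove that the block method reaches any width $\varepsilon$, at any confidence $1-\alpha$, in expected time $\varepsilon^{-C}\log(1/\alpha)$. This holds for bond and site percolation, in every dimension, on every lattice whose point group acts irreducibly. The main step is to show that at distance $\varepsilon$ above the threshold, a block of side polynomial in $1/\varepsilon$ already has a unique giant cluster. In particular, slab thresholds converge at a polynomial rate.
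\end{abstract}

\section{Introduction}

By a \emph{lattice} of dimension $d\geq2$ we mean a connected, locally finite graph $\Lambda$ drawn in $\R^d$, with finitely many vertices in each bounded set, which is invariant under a group $\mathcal L$ generated by $d$ independent translations. The linear parts of the isometries preserving $\Lambda$ form a finite group, the \emph{point group}. We call $\Lambda$ \emph{isotropic} if this group preserves no subspace other than $\{0\}$ and $\R^d$. Examples are $\Z^d$, the body-centred cubic, face-centred cubic and diamond lattices, and all plane lattices with a rotation of order at least three. In bond percolation the edges, and in site percolation the vertices, are open independently with probability $p$. In either case we call these the \emph{elements}, and write $p_c$ for the threshold above which there is an infinite open cluster.

Numerical estimates of $p_c$ are very precise, e.g.\ $0.2488126$ for bonds on $\Z^3$ \cite{LZ}, but rely on unproved scaling assumptions. Rigorous confidence intervals avoid these assumptions. They were introduced by Bollob\'as and Stacey \cite{BS} and Balister, Bollob\'as and Walters \cite{BBW}, and computed for plane lattices by Riordan and Walters \cite{RW}. Ball \cite{Ball} took the method to $\Z^3$, where he obtained the $99.9999\%$ intervals $[0.2485,0.2490]$ for bonds and $[0.3110,0.3118]$ for sites.

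The method guarantees that a reported interval is unlikely to be wrong. It does not say how large the blocks must be before a narrow interval is reported. That they can be taken large enough rests on the theorem of Grimmett and Marstrand \cite{GM}. For bonds on $\Z^d$, Duminil-Copin, Kozma and Tassion \cite{DKT} showed that a slab of thickness $\exp(C/\varepsilon^2)$ percolates at $p_c+\varepsilon$. In high dimensions the correct thickness was found by Gu, Hutchcroft and Li \cite{GHL}.

In 2026 the proof of a conjecture of Kozma and Nitzan \cite{KN} (see \cite{BR}) showed that $\Z^d$ does not percolate at $p_c$. Feng \cite{Feng} then proved, for bonds on $\Z^d$, that the critical probability of reaching distance $n$ decays like a power of $n$. This is the work closest to ours, and we use two of its ideas: comparing a cluster with fixed paths, and a second moment count along such paths. Demin \cite{Dem} has announced the same decay. We know that preprint only through \cite{Feng}, and it may overlap further with our estimates on $\Z^d$. Feng's bound could itself be made into a polynomial test for bonds on $\Z^d$, but the validity of that test would depend on the constants in the bound. The tests used in practice have explicit constants, and the upper one asks for uniqueness of a large cluster, which a one-arm bound does not supply.

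Section~2 recalls the block tests. Section~3 extends Feng's comparison to site percolation, and Section~4 uses it to bound the block size. In Section~5 we deduce:

\begin{thm}\label{main}
For bond or site percolation on any isotropic lattice there is a randomised procedure which, given $\varepsilon,\alpha\in(0,1/2)$, returns an interval of length at most $\varepsilon$, and is such that:
\begin{itemize}
\item the interval contains $p_c$ with probability at least $1-\alpha$;
\item the expected running time is at most $\varepsilon^{-C}\log(1/\alpha)$, where $C$ depends only on the lattice.
\end{itemize}
\end{thm}

The procedure runs the block tests on blocks of doubling size, and does not need to know $C$. We have run no new simulations, so we do not report new decimal digits of $p_c$. Section~6 treats the dependence on the dimension and says what remains open.

\section{Rigorous confidence intervals from blocks}

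Tile $\R^d$ by translates of a half-open fundamental parallelepiped of $n\mathcal L$, obtained by dilating a fixed one for $\mathcal L$. We call the tiles \emph{cells}, index them by $\Z^d$, and measure distance between cells in the supremum norm. We take $n$ large enough that each edge joins cells at distance at most one.

\begin{defn*}
For $i=1,2$, take two cells adjacent in direction $i$. The \emph{upper event} $E_n^i$ is that the subgraph induced by each cell has a unique largest open cluster, and that these two clusters are joined within the union of the cells. The \emph{lower event} $F_n$ is that an open path runs from a given cell to a cell at distance two.
\end{defn*}

\begin{lem}\label{tests}
If $\Prb_p(E_n^i)\geq0.8639$ for $i=1,2$, then the slab of cells $\Z^2\times\{0\}^{d-2}$ percolates, so $p\geq p_c$. If $\Prb_p(F_n)<11^{-d}$, then $p<p_c$.
\end{lem}

\begin{proof}
The upper events define a 1-independent bond model on $\Z^2$, in which an infinite path gives an infinite cluster of the slab. Every such model with marginals at least $0.8639$ percolates \cite{BBW}.

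Given an infinite open path, let $B_0$ be its first cell, and let $B_{j+1}$ be the cell it occupies just after its last visit within distance four of $B_j$. Consecutive $B_j$ are at distance five, and all pairs are at distance at least five. Their lower events all occur and are independent. There are at most $11^{dk}$ choices of $B_1,\dots,B_k$, so there is no infinite path if $\Prb_p(F_n)<11^{-d}$. This inequality persists when $p$ is slightly increased.
\end{proof}

The upper test is exactly that of \cite{RW,Ball}. The lower test is a cruder form of Ball's which applies to every lattice. Theorem~\ref{main} will follow from the next statement.

\begin{thm}\label{window}
For bond or site percolation on an isotropic lattice there is $c>0$ such that, for all large $n$:
\begin{itemize}
\item if $p\leq p_c-n^{-c}$ then $\Prb_p(F_n)\leq n^{-c}$;
\item if $p\geq p_c+n^{-c}$ then $\Prb_p(E_n^i)\geq1-n^{-c}$ for $i=1,2$.
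\end{itemize}
\end{thm}

The proof of the first part uses only that $F_n$ requires an open path of diameter proportional to $n$. It therefore applies to Ball's own lower event as well.

\section{Comparing a cluster with fixed paths}

We write $X\lr Y$ if an open path joins the sets $X$ and $Y$. In the site model all its vertices must be open. For bond percolation, Proposition~\ref{path} below is Theorem~2 of \cite{Feng}, with exponent $1/3$. We follow Feng's proof, adapted to hyperedges so as to include sites. An open hyperedge joins all of its vertices.

\begin{lem}\label{tilt}
Let the hyperedges of a finite hypergraph have size at most $D$, where $D\geq2$, and be open independently with arbitrary probabilities. Let $S,A,T$ be vertex sets, and let $b$ count the open clusters meeting $S$ but not $A$. Then, with $k=2^D$,
\[
\E[2^b;\,T\nlr S]\leq\Prb(T\nlr S)^{1/k}\,\E[2^b].
\]
\end{lem}

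\begin{proof}
By continuity we may take all probabilities in $(0,1)$. We may assume $T\neq\emptyset$. Identifying $T$ to one vertex and adding it to $A$ cannot increase $b$, and leaves $b$ unchanged on $\{T\nlr S\}$. So we may also assume $T=\{t\}$ with $t\in A$.

Colour $A$ red, and colour the vertices of $S\setminus A$ red or blue by fair coins. Let $\hat\Prb$ be the law conditioned on no cluster containing both colours. Under $\hat\Prb$ the configuration has density proportional to $2^b$, and given the configuration the $b$ clusters have independent fair colours. We must show that
\begin{equation}\label{goal}
\hat\Prb(t\nlr S)^k\leq\Prb(t\nlr S).
\end{equation}

Let $\mathcal B$ be the union of the blue clusters. We first show, by the method of \cite{BHK}, that increasing functions of $\mathcal B$ are positively correlated. Join each vertex of $S\setminus A$ to two new vertices $v_b,v_r$ by edges open with probability $z$, and condition on $v_b\nlr A\cup\{v_r\}$. As $z\to1$, exactly one edge of each pair is open with probability tending to one, so the cluster of $v_b$, less $v_b$, tends in law to $\mathcal B$.

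For fixed $z$, resample alternately the cluster of $v_b$ and that of $A\cup\{v_r\}$, each time using a fresh configuration from which the hyperedges meeting the other cluster are removed. This preserves the conditioned law. It also converges to it from a fixed start, since an all-closed configuration erases the past. After any number of steps the cluster of $v_b$ is increasing in the configurations used for it and decreasing in the others. Harris's inequality now gives the claim.

Given $\mathcal B$, the hyperedges disjoint from $\mathcal B$ have their original law. Hence $\hat\Prb(t\nlr S\mid\mathcal B)$ is increasing in $\mathcal B$.

We prove (\ref{goal}) by induction on the number of hyperedges. It is trivial if none contains $t$. Otherwise let $e\ni t$ have probability $x$. With $\hat\Prb_0$ denoting the measure after $e$ is deleted, put
\[
m=\hat\Prb_0(t\nlr S),\qquad u=\hat\Prb_0(t\nlr S,\ e\lr S),\qquad\beta=\hat\Prb_0(e\cap\mathcal B\neq\emptyset).
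\]
Opening $e$ respects the colouring exactly when $e$ misses $\mathcal B$, so
\[
\hat\Prb(t\nlr S)=M(x):=\frac{m-xu}{1-x\beta}.
\]
At most $D-1$ clusters meeting $e$ can be blue, and none can if $e\nlr S$. With the positive correlation, this gives
\[
\beta m\leq\hat\Prb_0(t\nlr S,\ e\cap\mathcal B\neq\emptyset)\leq(1-2/k)u .
\]
Thus $(k-1)(u-\beta m)\geq2\beta m$, and
\[
(M^k)''=\frac{kM^{k-2}(u-\beta m)\big[(k-1)(u-\beta m)-2\beta(m-xu)\big]}{(1-x\beta)^4}\geq0 .
\]
The left side of (\ref{goal}) is therefore convex in $x$, while the right side is affine. The cases $x=0$ and $x=1$ correspond to deleting $e$ and to contracting it into $t$, and hold by induction.
\end{proof}

\begin{prop}\label{path}
Consider bond or site percolation on a finite graph of degree at most $\Delta$, and let $a=2^{-\Delta-2}$. For vertex sets $W,A,T$ with $\Prb(W\lr A)>0$,
\[
\Prb(W\nlr T\mid W\lr A)\leq\max_\gamma\Prb(W\cup\gamma\nlr T)^a,
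\]
where $\gamma$ ranges over all paths from $W$ to $A$, open or not.
\end{prop}

\begin{proof}
Replace each vertex $v$ by a path $\tau_v$ on $\Delta+2$ nodes, with one end called $v^*$. Attach the edges at $v$ to distinct nodes of $\tau_v$ other than $v^*$. Add a path starting at a new node $o$, and join its other nodes, by one edge each, to an unused node other than $w^*$ of each $\tau_w$, $w\in W$. All degrees are now at most three, and $o$ and the $v^*$ have degree one.

In the bond model only the original edges are random. In the site model the edges of $\tau_v$ all take the state of $v$. The remaining edges are always open. Then $W\lr X$ is equivalent to $o\lr X^*=\{v^*:v\in X\}$.

On $\{o\lr A^*\}$, grow an open path $\Gamma$ from $o$ to $A^*$, choosing each step uniformly among those which can be completed to a self-avoiding open path to $A^*$. Fix a possible outcome $\gamma^*$, with node set $S$ and $\ell$ edges. Remove its edges, and let $b$ count the remaining open clusters which meet $S$ but not $A^*$.

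Each node of $S$ keeps at most one edge, so no remaining path passes through $S$. Hence a node of $S$ offers a second choice exactly when its cluster contains a later node of $\gamma^*$ or another node in $A^*$. The steps with only one choice are thus taken from the last nodes of $S$ in the $b$ clusters. So, if $\gamma^*$ is open, it is selected with probability $2^{b-\ell}$.

Given that $\gamma^*$ is open, the remaining edges form a hyperedge model with $D=\Delta+2$; in the site model the leftover edges of any $\tau_v$ used by $\gamma^*$ are surely open. Conditioning further on $\Gamma=\gamma^*$ tilts this model by $2^b$. By Lemma~\ref{tilt},
\[
\Prb(W\nlr T\mid\Gamma=\gamma^*)\leq\Prb(W\nlr T\mid\gamma^*\text{ open})^a .
\]
If $\gamma^*$ is open then so is a certain path $\gamma$ from $W$ to $A$. By Harris's inequality the last probability is at most $\Prb(W\cup\gamma\nlr T)$. Now average over $\gamma^*$.
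\end{proof}

\begin{cor}\label{chain}
Let $W$ be a connected set meeting $A_0$, and let $k\geq1$. Suppose that, for $0\leq i<k$, every connected $U\supseteq W$ meeting $A_i$ has $\Prb(U\nlr A_{i+1})\leq\delta\leq1$. Then $\Prb(W\nlr A_k)\leq k\delta^a$.
\end{cor}

\begin{proof}
We have $\Prb(W\nlr A_1)\leq\delta$, and $\Prb(W\lr A_i,\ W\nlr A_{i+1})\leq\delta^a$ for $i\geq1$.
\end{proof}

\section{Gaining a bound on the block size}

Fix an isotropic lattice, and let $a$ be as in Proposition~\ref{path}. Rescale so that edges have length at most $1$ and every point of $\R^d$ is within distance $1$ of every $\mathcal L$-orbit of vertices. Let $B(y,r)$ be the set of vertices within Euclidean distance $r$ of $y$. A vertex $x$ has an \emph{$r$-arm} if it is joined to a vertex at distance at least $r$. This event is determined inside $B(x,r+1)$. We fix a vertex $o$, and let $\pi(r)$ be the probability that it has an $r$-arm.

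In this section $p\geq p_c/2$. The constants $c,C>0$ depend only on the lattice and may change from line to line. Vertices at bounded distance are joined by a path of bounded length, which is open with probability at least $c$.

We show that either $\pi$ decays polynomially, or long paths can be extended in any direction in the following sense.

\begin{defn*}
Let $R\geq1$. Property $\PP(R,\delta)$ holds if, for every vertex $x$, every path $\gamma$ from $x$ to a vertex at distance at least $R$, and every $y\in\R^d$ with $|y-x|\leq10R$,
\[
\Prb\big(\gamma\nlr B(y,R)\text{ in }B(x,100R)\big)\leq\delta .
\]
\end{defn*}

\begin{lem}\label{tube}
Assume $\PP(R,\delta)$. Let $\sigma$ be a polygonal curve of length at most $\ell R$ from a vertex $x$ to a point $y$, and let $H$ be the set of vertices within $101R$ of $\sigma$. If $W\subseteq H$ is connected, contains $x$ and has diameter at least $2R$, then
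\[
\Prb\big(W\nlr B(y,R)\text{ in }H\big)\leq(\ell+1)\delta^a .
\]
\end{lem}

\begin{proof}
Take points $x=y_0,\dots,y_k=y$ along $\sigma$, with gaps at most $R$ and $1\leq k\leq\ell+1$. Put $A_i=B(y_i,R)$. A connected $U\supseteq W$ containing a vertex $x'\in A_i$ contains a path from $x'$ to distance $R$, and $B(x',100R)\subseteq H$. So Corollary~\ref{chain} applies in $H$.
\end{proof}

The property improves itself, much as crossing probabilities do in the planar rescaling argument of \cite{ACCFR}. This takes the place of the exploration process used in \cite{KN,Feng}, and gives the small error probabilities that we need later.

\begin{prop}\label{square}
There are constants $L>1$ and $\delta_0\in(0,1/2)$ such that $\PP(R,\delta)$ implies $\PP(LR,\delta^2)$ whenever $\delta\leq\delta_0$.
\end{prop}

\begin{proof}
Let $t=3/a$ and $L=2000td$. Take $x,\gamma,y$ as in the definition at scale $LR$, and stop $\gamma$ when it first reaches distance $LR$. Some coordinate, say the first, varies along $\gamma$ by at least $LR/\sqrt d$. Choose $x_1,\dots,x_t\in\gamma$ whose first coordinates have successive gaps between $300R$ and $302R$. Let $W_j\subseteq B(x_j,3R)$ be a subpath of $\gamma$ containing $x_j$, of diameter at least $2R$.

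Choose $t$ points on the line through $y$ in the first direction, $300R$ apart and within $(L-1)R$ of $y$. By the choice of $L$, we can arrange that their first coordinates all lie on one side of those of the $x_j$, at distance at least $300R$. Pair the two families from the inside outwards.

Join the $j$th pair by an arch: go up in the second direction to height $11LR+300jR$ above $x$, go straight across, and come down. Projected to the first two coordinates, the arches are nested and at least $300R$ apart. Each has length at most $50LR$. Their $101R$-neighbourhoods are therefore disjoint and lie in $B(x,100LR)$.

By Lemma~\ref{tube} and independence, the probability that no $W_j$ reaches $B(y,LR)$ is at most $(51L\delta^a)^t=(51L)^t\delta^3$. Take $\delta_0=(51L)^{-t}$.
\end{proof}

To start the process we look for a scale $\rho$ at which
\begin{equation}\label{flat}
\pi(r)\leq(\rho/r)^\eta\,\pi(\rho)\qquad\text{for }1\leq r\leq\rho .
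\end{equation}
The next lemma plays the part of Lemmas~5 and~6 of \cite{Feng}.

\begin{lem}\label{step}
Given $\kappa,\zeta\in(0,1)$, there are $\eta\in(0,1/4]$ and $\rho_0$ with the following property. If $\rho\geq\rho_0$ satisfies (\ref{flat}), there is a vector $u$ of length $\rho$ such that, for every $h$ in the point group and every path $\gamma$ from a vertex $x$ to distance at least $\kappa\rho$,
\[
\Prb\big(\gamma\nlr B(x+hu,\kappa\rho)\text{ in }B(x,2\rho)\big)\leq3\zeta .
\]
\end{lem}

\begin{proof}
Cover the shell $\rho\leq|v-o|\leq\rho+1$ by $N=N(\kappa,d)$ balls $T_i=B(o+u_i,\kappa\rho/2)$ with $|u_i|=\rho$. We choose a large $M\geq4/\kappa$ below, then $\eta$ with $1-M^{-2\eta}\leq\zeta^N/2$, and then a large $\rho_0$. Put $s=\rho/M^2$.

Let $\omega_s$ be the configuration in $B(o,s+1)$, and let
\[
q_i=\Prb\big(o\nlr T_i\text{ in }B(o,\rho+1)\mid\omega_s\big).
\]
By Harris's inequality, $\prod_iq_i\leq\Prb(o\text{ has no $\rho$-arm}\mid\omega_s)$. By (\ref{flat}), the mean of the right side given an $s$-arm is at most $\zeta^N/2$. So, given an $s$-arm, some $q_i$ is at most $\zeta$ with probability at least $1/2$. We can thus fix $i$ such that the increasing event
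\[
\mathcal S=\{o\text{ has an $s$-arm and }q_i\leq\zeta\}
\]
has probability at least $\pi(s)/2N$. Let $u=u_i$.

Let $g$ be a symmetry with linear part $h$. For $1\leq k\leq K=\lfloor\rho/10M\rfloor$, let $x_k$ be the first vertex of $\gamma$ at distance at least $10k$ from $x$. Choose $z_k\in g(o)+\mathcal L$ within distance $1$ of $x_k$, so that $|z_k-z_l|\geq7|k-l|$. Let $\mathcal S_k$ be the event that the translate of $g\mathcal S$ to $z_k$ occurs and that a fixed path of bounded length from $x_k$ to $z_k$ is open. It is determined inside $B(z_k,s+1)$. If $Z$ counts the $\mathcal S_k$ which occur, Harris's inequality gives $\E Z\geq cK\pi(s)/N$.

The events $\mathcal S_k$ and $\mathcal S_l$ are independent if $j=|k-l|\geq s$. If $1\leq j<s$ they require $j$-arms in disjoint balls, and (\ref{flat}) gives $\pi(j)\leq2(s/j)^{1/4}\pi(s)$. The case $j=1$ also shows that $s\pi(s)\geq c$. Hence
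\[
\operatorname{Var}Z\leq K\pi(s)+2K\sum_{1\leq j<s}\pi(j)^2\leq CKs\,\pi(s)^2\leq\frac{CN^2}{M}(\E Z)^2 .
\]

Let $V$ be the event in the statement. As $|z_k-x|\leq\kappa\rho/2$, the definition of $\mathcal S$ gives $\Prb(V\mid\mathcal S_k)\leq\zeta$. Therefore
\[
\Prb(V)\leq\Prb\big(Z\leq\tfrac12\E Z\big)+\frac{2\,\E[Z;V]}{\E Z}\leq\frac{CN^2}{M}+2\zeta ,
\]
which is at most $3\zeta$ for large $M$.
\end{proof}

\begin{prop}\label{dich}
There are constants $\eta\in(0,1/4]$ and $C_0$ such that, for all $p\geq p_c/2$ and $R\geq1$, one of the following holds:
\begin{enumerate}
\item[(i)] for $1\leq r\leq R$, each vertex has an $r$-arm with probability at most $C_0r^{-\eta}$;
\item[(ii)] $\PP(R',\delta_0)$ holds for some $R'\leq C_0R$.
\end{enumerate}
\end{prop}

\begin{proof}
By isotropy, the orbit of a nonzero vector under the point group spans $\R^d$ and sums to zero. By compactness there is $c_0\in(0,1]$ with $\max_h\langle hu,w\rangle\geq c_0|u||w|$ for all $u,w$. Put $K=4/c_0$ and $k_0=1+20K/c_0$. Apply Lemma~\ref{step} with $\kappa=1/k_0$ and with $\zeta$ such that $k_0(3\zeta)^a\leq\delta_0$.

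Let $\rho$ maximise $r^\eta\pi(r)$ on $[1,R]$. If $\rho<\rho_0$ then $\pi(r)\leq\rho_0^\eta r^{-\eta}$ on this range. For $r\geq2$ any vertex has an $r$-arm with probability at most $C\pi(r-1)$, so (i) holds.

Otherwise Lemma~\ref{step} applies to $\rho$, and we verify $\PP(R',\delta_0)$ for $R'=K\rho$. Given $x,\gamma,y$, stop $\gamma$ when it first reaches distance $R'$. Let $y_0=x$ and $y_{i+1}=y_i+h_iu$, where $h_i$ maximises $\langle h_iu,y-y_i\rangle$. While $|y-y_i|\geq R'/2$, each step reduces this distance by at least $c_0\rho/2$. So there is a first $k\geq1$ with $|y-y_k|\leq R'/2+\rho$, and $k\leq k_0$.

By Lemma~\ref{step}, the sets $W=\gamma$ and $A_i=B(y_i,i\kappa\rho)$ satisfy the hypothesis of Corollary~\ref{chain} in $B(x,100R')$, with $\delta=3\zeta$. As $A_k\subseteq B(y,R')$, this gives (ii).
\end{proof}

In case (i), a small decrease in $p$ makes long paths very unlikely. The argument is that of Duminil-Copin, Raoufi and Tassion \cite{DRT}.

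\begin{lem}\label{sub}
If (i) holds at $p$ and $R\geq C$, then at parameter $p-\varepsilon\geq0$ each vertex has an $R$-arm with probability at most $\exp(-c\varepsilon R^\eta)$.
\end{lem}

\begin{proof}
Let $f(p')$ be the probability that $x$ has an $R$-arm. Suppose that a randomised algorithm decides this event and examines each element with probability at most $\lambda$. Then the inequality of \cite{OSSS}, with Russo's formula, gives $f(1-f)\leq\lambda f'$.

Choose an integer $k\in[1,R]$ uniformly, and explore the clusters in $B(x,R+1)$ of the shell $k-1\leq|v-x|\leq k$. This decides the event. An element at distance $r$ from $x$ is examined only if $|r-k|\leq4$ or one of boundedly many nearby vertices has an $(|r-k|-3)$-arm. Since (i) also holds for all $p'\leq p$, averaging over $k$ gives $\lambda\leq CR^{-\eta}$. Also $f\leq1/2$. So $f'\geq cR^\eta f$ on $(0,p)$, and we integrate.
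\end{proof}

In case (ii) we must prove uniqueness. We first need a crude bound on connection probabilities. The topological step follows van den Berg and Don \cite{BD}.

\begin{lem}\label{two}
If $m\geq2$ and $\PP(m,1/2)$ holds, then any vertices $v,w$ with $|v-w|\leq2m$ are joined in $B(v,C_1m)$ with probability at least $m^{-C_1}$, for a constant $C_1$.
\end{lem}

\begin{proof}
Call $z\in\R^d$ \emph{good} if some vertices $v,w$ with $|w-v-z|\leq C$ are joined in $B(v,Cm)$ with probability at least $m^{-C}$. Translating and opening two paths of bounded length, we see that the same then holds for all such pairs, with a larger constant. So if $z,z'$ are good then so are $-z$, $hz$ and, by Harris's inequality, $z+z'$. We use these operations a bounded number of times, so the constants stay bounded.

By $\PP(m,1/2)$ and a union bound, some vertex $x$ has an $m$-arm with probability at least $cm^{-d}$. Consider the vertices joined to $x$ in $B(x,m+1)$ with probability less than $c'm^{-2d}$. If $c'$ is small then, with positive probability, $x$ has an $m$-arm avoiding all of them. This gives a curve $f:[0,1]\to\R^d$ of good vectors with $f(0)=0$, $|f(1)|\geq m$ and $|f|\leq m+1$. Extend it to $\R$ by $f(t+1)=f(t)+f(1)$.

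By isotropy and compactness there are $h_1,\dots,h_d$ such that the linear map $J(t)=\sum t_ih_if(1)$ has $\|J^{-1}\|\leq C/m$. The continuous map $F(t)=\sum h_if(t_i)$ satisfies $|F-J|\leq Cm$. If $|z|\leq2m$, Brouwer's theorem applied to $t\mapsto J^{-1}(z-F(t)+J(t))$ gives $t$ with $F(t)=z$ and $|t|\leq C$. So $z$ is a sum of boundedly many good vectors.
\end{proof}

The uniqueness argument counts the places where two clusters almost meet, in the spirit of \cite{AKN,Cerf}.

\begin{prop}\label{super}
There are constants $\theta>0$ and $n_0$ such that, if $\PP(R,\delta_0)$ holds and $n\geq\max(n_0,R^{2/\theta})$, then $\Prb(E_n^i)\geq1-n^{-1/4}$ for $i=1,2$.
\end{prop}

\begin{proof}
Let $m=L^jR$ with $j$ maximal subject to $m\leq n^\theta$. Then $L^{j+1}>n^{\theta/2}$, so Proposition~\ref{square} gives $\PP(m,\delta)$ with $\delta\leq\exp(-n^{c\theta})$.

Let $Q$ be one of the two cells or their union, and let $H$ be the subgraph it induces. Call a point \emph{deep} if its distance from the complement of $Q$ exceeds $C_2m$, where $C_2=C_1+102$. Choose $N\geq c(n/m)^d$ deep points $z_l$ more than $2C_2m$ apart, and put $A_l=B(z_l,m)$. Call a cluster of $H$ \emph{dense} if it meets every $A_l$.

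\emph{Long clusters are dense.} Let $v$ be a deep vertex. As $Q$ is convex, Lemma~\ref{tube} applies in $H$ to the segment from $v$ to $z_l$ and the initial part of any path from $v$ to distance $2m$. Proposition~\ref{path} with $W=\{v\}$ then gives
\[
\Prb(v\text{ has a $2m$-arm},\ v\nlr A_l\text{ in }H)\leq(Cn\delta^a)^a .
\]
Also, by $\PP(m,\delta)$, some deep vertex has a $2m$-arm with probability at least $1-\delta$. So with probability at least $1-1/n$ such vertices exist and all lie in dense clusters.

\emph{There is at most one dense cluster.} For $x,y\in A_1$, let $D_{xy}$ be the event that they lie in different dense clusters. Let $X$ count the closed elements which are pivotal for $\{x\lr y\text{ in }H\}$, and let $Y$ count the open elements of $H$. By Russo's formula and the Cauchy--Schwarz inequality,
\begin{equation}\label{piv}
\E X=p^{-1}\operatorname{Cov}\big(\mathbf 1_{\{x\lr y\text{ in }H\}},Y\big)\leq Cn^{d/2}.
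\end{equation}

Condition on the cluster $\mathcal C$ of $x$, and suppose it is dense. Obtain $H'$ from $H$ by deleting $\mathcal C$ and, in the site model, its neighbours. The configuration on $H'$ is still independent percolation. Suppose $y\in H'$. Let $T_l$ be the set of vertices of $H'$ in $B(z_l,(C_1+1)m)$ which have a deleted neighbour. Each $l$ with $y\lr T_l$ in $H'$ contributes a different element to $X$.

Take $v\in A_l\cap H'$ and $w\in A_l\cap\mathcal C$. A path from $v$ to $w$ in $B(v,C_1m)$ meets $T_l$ before it leaves $H'$. So Lemma~\ref{two} gives $\Prb(v\lr T_l\text{ in }H')\geq m^{-C_1}$. Applying Proposition~\ref{path} in $H'$, and using $1-(1-q)^a\geq aq$, we obtain
\[
\Prb(y\lr T_l\text{ in }H')\geq a\,m^{-C_1}\,\Prb(y\lr A_l\text{ in }H').
\]
Summing over $l$ and averaging over $\mathcal C$ gives $\E X\geq am^{-C_1}N\,\Prb(D_{xy})$. By (\ref{piv}) and a union bound over $x$ and $y$, two dense clusters exist with probability at most $Cm^{C_1+3d}n^{-d/2}$. This is at most $Cn^{-1/2}$ if $\theta$ is small.

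\emph{The upper event.} Suppose both conclusions hold for all three choices of $Q$. The dense cluster of a cell has at least $c(n/m)^d$ vertices. Any other cluster either has no deep vertex, or lies within $2m$ of one, so it has at most $Cmn^{d-1}$ vertices. For small $\theta$ the dense cluster is therefore the unique largest. It contains a deep vertex with a $2m$-arm, and this vertex is also deep in the union of the cells. So the largest clusters of both cells lie in the single dense cluster of the union.
\end{proof}

\section{Results}

\begin{proof}[Proof of Theorem~\ref{window}]
Put $\varepsilon=n^{-\eta\theta/4}$, where we may assume $\theta\leq1$.

By Proposition~\ref{super} and Lemma~\ref{tests}, case (ii) of Proposition~\ref{dich} cannot occur below $p_c$. So (i) holds at $p_c-\varepsilon/2$ for every $R$. The event $F_n$ requires one of $Cn^d$ vertices to have a $cn$-arm. For $p\leq p_c-\varepsilon$, Lemma~\ref{sub} therefore gives $\Prb_p(F_n)\leq Cn^d\exp(-c\varepsilon n^\eta)$, which proves the first part.

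Now let $p\geq p_c+\varepsilon$ and $R=n^{\theta/2}/C_0$. Suppose that (i) holds, and choose $n'$ of order $R$ such that $F_{n'}$ requires an $R$-arm. For large $n$, Lemma~\ref{sub} gives
\[
\Prb_{p-\varepsilon}(F_{n'})\leq CR^d\exp(-c\varepsilon R^\eta)<11^{-d}.
\]
By Lemma~\ref{tests} this contradicts $p-\varepsilon\geq p_c$. So (ii) holds, and Proposition~\ref{super} proves the second part.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a dyadic grid in $[0,1]$ with mesh between $\varepsilon/8$ and $\varepsilon/4$, an admissible cell size $n_1$, and $\tau=11^{-d}/4$. In round $j=1,2,\dots$ take $n=2^jn_1$. At each grid point, simulate each of $F_n,E_n^1,E_n^2$ independently
\[
N_j=\left\lceil\tau^{-2}\log\frac{54\cdot2^{(d+2)j}}{\varepsilon\alpha}\right\rceil
\]
times. Accept the point as a lower bound if $F_n$ has frequency at most $2\tau$, and as an upper bound if both upper events have frequency at least $0.9$. Always accept $0$ as a lower bound and $1$ as an upper bound. Stop when there are an accepted lower bound $p^-$ and upper bound $p^+$ with $0\leq p^+-p^-\leq\varepsilon$, and report $[p^-,p^+]$.

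Call a round \emph{accurate} if every frequency in it is within $\tau$ of the true probability. A round has at most $27/\varepsilon$ frequencies, so by Hoeffding's inequality round $j$ is inaccurate with probability at most $\alpha2^{-(d+2)j}$. If all rounds are accurate, Lemma~\ref{tests} shows that all accepted bounds are correct. This has probability at least $1-\alpha$.

By Theorem~\ref{window}, any accurate round with $n\geq\varepsilon^{-C}$ stops the procedure. Round $j$ simulates at most $C2^{dj}N_j/\varepsilon$ elements. The rounds up to the first with $n\geq\varepsilon^{-C}$ therefore cost $\varepsilon^{-C'}\log(1/\alpha)$. Each later round $j$ is reached with probability at most $2^{-(d+2)(j-1)}$, so their expected total cost obeys the same bound.
\end{proof}

\begin{cor}
For bond or site percolation on an isotropic lattice:
\begin{enumerate}
\item For large $n$, the slab of cells $\Z^2\times\{0\}^{d-2}$ has threshold at most $p_c+n^{-c}$.
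\item At $p_c$, a vertex has an $r$-arm with probability at most $C_0r^{-\eta}$.
\item An interval of length $\varepsilon<1/2$ which certainly contains $p_c$ can be computed in time $\exp(\varepsilon^{-C})$.
\end{enumerate}
\end{cor}

\begin{proof}
Part 1 combines Theorem~\ref{window} and Lemma~\ref{tests}. For part 2, let $p$ increase to $p_c$ in (i). For part 3, replace simulation by enumeration of all configurations.
\end{proof}

Part 1 replaces the bound $C/\sqrt{\log n}$ of \cite{DKT}. Part 2 extends Feng's theorem to site percolation and to all isotropic lattices.

A power of $n$ is the right form for Theorem~\ref{window}. Indeed $\Prb_{p_c}(F_n)\geq11^{-d}$ by Lemma~\ref{tests}, and as in (\ref{piv}) the derivative of $\Prb_p(F_n)$ near $p_c$ is at most $Cn^{d/2}$. So the first part fails for every $c>d/2$.

\section{Higher dimensions and other lattices}

Blocks have volume exponential in $d$, and Ball notes that his method becomes impractical as $d$ grows. For bond percolation on $\Z^d$, known mean-field estimates allow us to avoid blocks in all but finitely many dimensions.

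\begin{cor}
For bond percolation on $\Z^d$, an interval as in Theorem~\ref{main} can be found in expected time $(d/\varepsilon)^C\log(1/\alpha)$, with one constant $C$ for all $d\geq2$.
\end{cor}

\begin{proof}
There is $d_0$ such that, for $d\geq d_0$ and $p<p_c$, the mean cluster size is at most $1/(p_c-p)$. This is the differential inequality of Aizenman and Newman \cite{AN}, combined with the $O(1/d)$ triangle bound of Hara and Slade \cite{HS}. For $p>p_c$ the cluster of the origin is infinite with probability at least $p-p_c$ (see \cite{DT}).

Theorem~\ref{main} covers $d<d_0$. For $d\geq d_0$ put $s=\varepsilon/4$, and let $\psi(p)$ be the probability that this cluster has at least $4/s^2$ vertices. Then $\psi(p)\leq s/4$ for $p\leq p_c-s$, and $\psi(p)\geq s$ for $p\geq p_c+s$. Within the stated time, and with probability at least $1-\alpha$, we can estimate $\psi$ with error less than $s/4$ throughout a grid of mesh at most $s$. Take consecutive grid points $p<p'$ with estimates at most $s/2$ and more than $s/2$ respectively, and report $[p-s,p'+s]$.
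\end{proof}

Our results fall short of the ideal statement in two ways. First, Theorem~\ref{main} should hold for every lattice. We use isotropy in Proposition~\ref{dich} and Lemma~\ref{two} to turn one direction of growth into all directions, and we have not been able to remove it. Layered lattices such as graphite are therefore not covered. Secondly, the exponent given by our proof is enormous. Scaling theory predicts that on $\Z^3$ blocks of side about $\varepsilon^{-0.88}$ suffice. If so, the procedure will stop at that size without any change, but we cannot prove that it does.

\begin{thebibliography}{99}
\small
\bibitem{ACCFR} M. Aizenman, J. T. Chayes, L. Chayes, J. Fr\"ohlich and L. Russo, On a sharp transition from area law to perimeter law in a system of random surfaces, \emph{Comm. Math. Phys.} 92 (1983).
\bibitem{AKN} M. Aizenman, H. Kesten and C. M. Newman, Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation, \emph{Comm. Math. Phys.} 111 (1987).
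\bibitem{AN} M. Aizenman and C. M. Newman, Tree graph inequalities and critical behavior in percolation models, \emph{J. Stat. Phys.} 36 (1984).
\bibitem{BBW} P. Balister, B. Bollob\'as and M. Walters, Continuum percolation with steps in the square or the disc, \emph{Random Structures Algorithms} 26 (2005).
\bibitem{Ball} N. Ball, Rigorous confidence intervals on critical thresholds in 3 dimensions, arXiv:1312.0961.
\bibitem{BD} J. van den Berg and H. Don, A lower bound for point-to-point connection probabilities in critical percolation, \emph{Electron. Commun. Probab.} 25 (2020).
\bibitem{BHK} J. van den Berg, O. H\"aggstr\"om and J. Kahn, Some conditional correlation inequalities for percolation and related processes, \emph{Random Structures Algorithms} 29 (2006).
\bibitem{BR} A. Blanc-Renaudie, Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$, arXiv:2610.10502.
\bibitem{BS} B. Bollob\'as and A. Stacey, Approximate upper bounds for the critical probability of oriented percolation in two dimensions based on rapidly mixing Markov chains, \emph{J. Appl. Probab.} 34 (1997).
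\bibitem{Cerf} R. Cerf, A lower bound on the two-arms exponent for critical percolation on the lattice, \emph{Ann. Probab.} 43 (2015).
\bibitem{Dem} Demin, Polynomial one-arm decay and the correlation length in Bernoulli percolation, Zenodo preprint (2026).
\bibitem{DKT} H. Duminil-Copin, G. Kozma and V. Tassion, Upper bounds on the percolation correlation length, arXiv:1902.03207.
\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion, Sharp phase transition for the random-cluster and Potts models via decision trees, \emph{Ann. of Math.} 189 (2019).
\bibitem{DT} H. Duminil-Copin and V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation on $\Z^d$, \emph{Enseign. Math.} 62 (2016).
\bibitem{Feng} Y. Feng, Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher, arXiv:2612.24674.
\bibitem{GM} G. R. Grimmett and J. M. Marstrand, The supercritical phase of percolation is well behaved, \emph{Proc. Roy. Soc. London A} 430 (1990).
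\bibitem{GHL} C. Gu, T. Hutchcroft and X. Li, Diffusivity and metric exponents for slightly supercritical percolation in high dimensions, arXiv:2611.30115.
\bibitem{HS} T. Hara and G. Slade, Mean-field critical behaviour for percolation in high dimensions, \emph{Comm. Math. Phys.} 128 (1990).
\bibitem{KN} G. Kozma and S. Nitzan, A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality, arXiv:2401.12397.
\bibitem{LZ} C. D. Lorenz and R. M. Ziff, Precise determination of the bond percolation thresholds and finite-size scaling corrections for the sc, fcc, and bcc lattices, \emph{Phys. Rev. E} 57 (1998).
\bibitem{OSSS} R. O'Donnell, M. Saks, O. Schramm and R. Servedio, Every decision tree has an influential variable, \emph{Proc. 46th FOCS} (2005).
\bibitem{RW} O. Riordan and M. Walters, Rigorous confidence intervals for critical probabilities, arXiv:math/0702232.
\end{thebibliography}

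\end{document}
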